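\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{question}[prop]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\dc}{\textup{dc}}
\newcommand{\nd}{\textup{nd}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ncl}[1]{\overline{#1}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bfw}{\mathbf{w}}

\numberwithin{equation}{section}

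\title{Probabilistic nilpotence in groups of unbounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a random simple commutator $[x_1,\ldots,x_{k+1}]$ in a group $G$ is trivial with probability at least $\alpha>0$. Martino, Tointon, Valiunas and Ventura showed, for a wide class of sampling methods, that if $G$ is finitely generated then it has a $k$-step nilpotent subgroup whose index is bounded in terms of $k$, $\alpha$ and the rank of $G$. They asked what can be said independently of the rank. We show that, whether or not it is finitely generated, $G$ has a $2k$-step nilpotent normal subgroup $\Gamma$ such that $[G:\Gamma]$ and $|\gamma_{2k}(\Gamma)|$ are bounded independently of the rank (Theorem \ref{thm:main}), and that $2k$ is optimal for every $k$ (Proposition \ref{prop:sharp}). For finite groups the case $k=1$ is due to P.~M.~Neumann and the case $k=2$ to Eberhard and Shumyatsky. We also obtain quasipolynomial bounds for finite and finitely generated groups (Theorem \ref{thm:quasi}), and a rank-free algebraic characterisation of the groups in question (Theorem \ref{thm:char}). Finally, we show that a compact group in which $[x_1,\ldots,x_{k+1}]=1$ with positive probability has an open $k$-step nilpotent subgroup (Theorem \ref{thm:compact}), answering a second question of Martino, Tointon, Valiunas and Ventura.
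\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a finite group $G$ and $k\in\N$, let $\dc^k(G)$ be the probability that independent, uniformly distributed elements $x_1,\ldots,x_{k+1}$ of $G$ satisfy $[x_1,\ldots,x_{k+1}]=1$. Here $[x,y]=x^{-1}y^{-1}xy$, and longer commutators are bracketed from the left. This number is known as the \emph{degree of $k$-step nilpotence} of $G$, and the basic problem concerning it is to describe the groups for which it is bounded away from zero. Writing $G=\gamma_1(G)\ge\gamma_2(G)\ge\cdots$ for the lower central series, the answer for $k=1$ is as follows.

\begin{theorem}[P. M. Neumann {\cite[Theorem 1]{neumann}}]\label{thm:neumann}
If $G$ is a finite group with $\dc^1(G)\ge\alpha>0$ then there is a normal subgroup $\Gamma\lhd G$ with $[G:\Gamma]\le\alpha^{-1}+1$ and $|\gamma_2(\Gamma)|\le\exp(O(\alpha^{-O(1)}))$.
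\end{theorem}

In an infinite group one can follow Antol\'in, Martino and Ventura \cite{amv} and sample with a sequence $M=(\mu_n)_{n=1}^\infty$ of probability measures. We write $\dc^k_\mu(G)$ for the probability that $[x_1,\ldots,x_{k+1}]=1$ when the $x_i$ are independent with law $\mu$, and set
\[
\dc^k_M(G)=\limsup_{n\to\infty}\dc^k_{\mu_n}(G).
\]
Some hypothesis on $M$ is needed, and we use the two introduced by Tointon \cite{tointon}.

\begin{definition}[uniform detection and measurement of index]
Let $\pi:(0,1]\to(0,1]$ be non-decreasing, with limit $0$ at $0$. The sequence $M$ \emph{detects index uniformly at rate $\pi$} if, given $\eps>0$, all sufficiently large $n$ have the property that $\mu_n(H)\le\pi(1/m)+\eps$ for all $m\in\N$ and all subgroups $H$ of index at least $m$. It \emph{measures index uniformly} if the supremum of $|\mu_n(xH)-1/[G:H]|$ over all cosets $xH$ of all subgroups tends to $0$, where $1/\infty=0$.
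\end{definition}

The second property implies the first, with $\pi$ the identity. It holds for the constant sequence of uniform measures on a finite group. By \cite[Theorems 1.11 \& 1.12]{tointon} it also holds for the steps of a lazy simple random walk on a finitely generated group, and for the uniform measures on a F\o lner sequence. Extending a result of Shalev \cite{shalev} on finite groups, Martino, Tointon, Valiunas and Ventura proved the following theorem.

\begin{theorem}[Martino--Tointon--Valiunas--Ventura {\cite[Theorem 1.5]{mtvv}}]\label{thm:mtvv}
Suppose that $G$ is generated by $r$ elements, that $M$ detects index uniformly at rate $\pi$, and that $\dc^k_M(G)\ge\alpha>0$. Then some subgroup of $G$ of index $O_{r,k,\pi,\alpha}(1)$ is $k$-step nilpotent.
\end{theorem}

In contrast to Theorem \ref{thm:neumann}, the bound here depends on the rank $r$. It is shown in \cite[\S7]{mtvv} that this is unavoidable, and that the conclusion can fail altogether if $G$ is not finitely generated. The authors therefore ask for a description of the groups with $\dc_M^k(G)\ge\alpha$ in which the rank plays no part \cite[Question 1.10]{mtvv}; Shalev and Green have asked essentially the same question (see \cite[\S1]{es}). An example of Eberhard \cite[\S2.7]{eberhard} shows that one cannot simply replace $\gamma_2$ by $\gamma_{k+1}$ in Theorem \ref{thm:neumann}. For finite groups and $k=2$ the correct statement was found by Eberhard and Shumyatsky.

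\begin{theorem}[Eberhard--Shumyatsky {\cite[Theorem 1.1]{es}}]\label{thm:es}
If $G$ is a finite group with $\dc^2(G)\ge\alpha>0$ then there is a $4$-step nilpotent subgroup $\Gamma$ of $G$ such that $[G:\Gamma]$ and $|\gamma_4(\Gamma)|$ are $O_\alpha(1)$.
\end{theorem}

They leave open the case $k\ge3$. In that range Shalev \cite{shalev} and Palac\'in \cite{palacin} give a $k$-step nilpotent normal subgroup whose quotient has bounded exponent, and indeed is uniformly locally finite. As far as we are aware, however, it was not known that a finite group with $\dc^3(G)\ge\alpha$ has a nilpotent subgroup whose index and step are both bounded in terms of $\alpha$.

Our main result treats every $k$ and every group, with the same hypothesis on $M$ as Theorem \ref{thm:mtvv}.

\begin{theorem}\label{thm:main}
Let $k\in\N$, let $G$ be a group, and let $M$ be a sequence of measures on $G$ that detects index uniformly at rate $\pi$. If $\dc^k_M(G)\ge\alpha>0$ then $G$ has a $2k$-step nilpotent normal subgroup $\Gamma$ such that $[G:\Gamma]$ and $|\gamma_{2k}(\Gamma)|$ are $O_{k,\pi,\alpha}(1)$.
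\end{theorem}

The number $2k$ is the best possible, even for finite $p$-groups.

\begin{prop}\label{prop:sharp}
Let $k,d\in\N$ and let $p$ be a prime. There is a finite $p$-group $G$ with $\dc^k(G)\ge p^{-O_k(1)}$ in which every $(2k-1)$-step nilpotent subgroup has index at least $p^{d/2}$.
\end{prop}

The centraliser in $\Gamma$ of $\gamma_{2k-1}(\Gamma)$ is $(2k-1)$-step nilpotent and has index at most $|\gamma_{2k-1}(\Gamma)|!$ in $\Gamma$. Proposition \ref{prop:sharp} therefore shows that neither occurrence of $2k$ in Theorem \ref{thm:main} can be reduced. We prove Theorem \ref{thm:main} in Section \ref{sec:structure} and Proposition \ref{prop:sharp} in Section \ref{sec:sharp}.

The proof of Theorem \ref{thm:main} is elementary, and differs from that of Theorem \ref{thm:es} in using neither a reduction to soluble groups nor the structure theory of biased multilinear maps. Its starting point is that the equation $[x_1,\ldots,x_{k+1}]=1$ still holds with significant probability when each $x_i$ is replaced by its normal closure. The advantage of the new equation is that its solutions in any one variable form a subgroup.

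\bigskip\noindent\textsc{Quasipolynomial bounds.}
The bounds given by the proof of Theorem \ref{thm:main} are effective, but lose an exponential each time we pass to the normal core of a subgroup. For finite groups, and hence for finitely generated groups, we can avoid these losses if we do not insist that $\Gamma$ be normal.

\begin{theorem}\label{thm:quasi}
Let $k\in\N$, let $G$ be a finitely generated group, and let $M$ be a sequence of measures on $G$ that measures index uniformly. If $\dc^k_M(G)\ge\alpha>0$ then $G$ has a $2k$-step nilpotent subgroup $\Gamma$ such that $[G:\Gamma]$ and $|\gamma_{2k}(\Gamma)|$ are at most
\[
\exp\big(O_k(\log^{O_k(1)}(2/\alpha))\big).
\]
In particular, this applies to every finite group $G$ with $\dc^k(G)\ge\alpha$.
\end{theorem}

We prove Theorem \ref{thm:quasi} in Section \ref{sec:bounds}. It is the only one of our main results that relies on the classification of finite simple groups. When $k=1$ its bound on $|\gamma_2(\Gamma)|$ is better than that of Theorem \ref{thm:neumann}, but its bound on the index is worse. We have not been able to answer the following question.

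\begin{question}
Does Theorem \ref{thm:quasi} hold with bounds of the form $(2/\alpha)^{O_k(1)}$?
\end{question}

\bigskip\noindent\textsc{An algebraic characterisation.}
Theorem \ref{thm:main} gives a necessary condition for $\dc_M^k(G)$ to be large. Along the way we obtain a condition that is both necessary and sufficient, and so gives an answer to \cite[Question 1.10]{mtvv} in the two-sided form in which it was asked.

\begin{definition}[large sets]
Let $n\ge1$. A subset of $G$ is \emph{$n$-large} if it contains a subgroup of index at most $n$. For $m\ge2$, a set $R\subset G^m$ is \emph{$n$-large} if there is a subgroup $H$ of index at most $n$ such that the fibre
\[
R_x=\{y\in G^{m-1}:(x,y)\in R\}
\]
is $n$-large for every $x\in H$. We say that $G$ is \emph{$k$-step nilpotent up to index $n$} if the set of solutions to $[x_1,\ldots,x_{k+1}]=1$ is $n$-large.
\end{definition}

In other words, the commutator is trivial provided that each $x_i$ lies in a certain subgroup of index at most $n$, which is allowed to depend on $x_1,\ldots,x_{i-1}$.

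\begin{theorem}\label{thm:char}
Let $k\in\N$, and let $M$ be a sequence of measures on a group $G$.
\begin{enumerate}
\item If $M$ detects index uniformly at rate $\pi$ and $\dc_M^k(G)\ge\alpha>0$ then $G$ is $k$-step nilpotent up to index $O_{k,\pi,\alpha}(1)$.
\item If $M$ measures index uniformly and $G$ is $k$-step nilpotent up to index $n$ then $\dc_M^k(G)\ge n^{-(k+1)}$.
\end{enumerate}
\end{theorem}

If $G$ is $k$-step nilpotent up to index $n$ then the intersection of its subgroups of index at most $n$ is $k$-step nilpotent, so Theorem \ref{thm:char} contains Theorem \ref{thm:mtvv}. The closest earlier results are the commutator covering condition of \cite{es}, which characterises the finite groups with $\dc^2(G)$ large, and Palac\'in's theorem that probabilistically nilpotent groups are virtually FC-nilpotent in various model-theoretic settings \cite{palacin}. Hempel and Palac\'in \cite{hp} show that an FC-nilpotent group is virtually nilpotent if the relevant conjugacy classes are uniformly bounded in each factor of a series, but our hypotheses do not directly supply such a series.

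We also have a version of Theorem \ref{thm:main} that makes no reference to measures.

\begin{corollary}\label{cor:bfc}
If $G$ is $k$-step nilpotent up to index $n$ then it has a $2k$-step nilpotent normal subgroup $\Gamma$ such that $[G:\Gamma]$ and $|\gamma_{2k}(\Gamma)|$ are $O_{k,n}(1)$. In particular, this holds if every commutator $[x_1,\ldots,x_k]$ in $G$ has at most $n$ conjugates.
\end{corollary}

The groups in the last sentence were singled out in \cite[\S1]{es}. Detomi, Morigi and Shumyatsky \cite{dms} showed, under a more general covering condition, that they have a nilpotent subgroup with index and step bounded in terms of $k$ and $n$. We prove Theorem \ref{thm:char} in Section \ref{sec:char} and Corollary \ref{cor:bfc} in Section \ref{sec:structure}.

\bigskip\noindent\textsc{Compact groups.}
In our last result we show that compactness can stand in for finite generation in the qualitative form of Theorem \ref{thm:mtvv}. This answers \cite[Question 1.20]{mtvv}.

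\begin{theorem}\label{thm:compact}
Let $G$ be a compact Hausdorff group. If the solutions to $[x_1,\ldots,x_{k+1}]=1$ form a set of positive Haar measure in $G^{k+1}$ then $G$ has an open $k$-step nilpotent subgroup.
\end{theorem}

This was proved for $k=1$ by Hofmann and Russo \cite{hr}, for profinite groups in \cite[Theorem 1.19]{mtvv}, and for $k=2$ by Abdollahi and Soleimani Malekan \cite{as1}, who give partial results for general $k$ in \cite{as2}. The short proof is in Section \ref{sec:compact}, and is independent of the rest of the paper.

\bigskip\noindent\textsc{Conventions.}
A group $G$ is $k$-step nilpotent if $\gamma_{k+1}(G)=1$. We write $x^g=g^{-1}xg$, and $\ncl{x}$ for the normal closure of $x$ in the ambient group. Logarithms are to base $2$. Outside Section \ref{sec:compact}, all measures are discrete probability measures.

\section{Commutators of normal closures}\label{sec:closures}

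In this section we replace $\dc^k_M(G)$ by a quantity $\nd^k(G)$ that is defined in terms of normal closures and does not depend on $M$. We use the following standard facts throughout.

\begin{lemma}\label{lem:calculus}
Let $A,B,C,A_1,A_2,\ldots$ be normal subgroups of a group.
\begin{enumerate}
\item We have $[A,B]=[B,A]\le A\cap B$, and $[\,\cdot\,,B]$ distributes over arbitrary products of normal subgroups.
\item We have $[A,B,C]\le[A,C,B]\,[A,[B,C]]$ and $[A,[B,C]]\le[A,B,C]\,[A,C,B]$.
\item Deleting entries from $[A_1,\ldots,A_m]$ can only make it larger.
\item A commutator of $A_1,\ldots,A_m$, however bracketed, is contained in the product of the subgroups $[A_{\sigma(1)},\ldots,A_{\sigma(m)}]$ with $\sigma\in\Sym(m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is elementary and implies (3). Part (2) is the three subgroups lemma, and (4) follows by repeated use of its second inclusion.
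\end{proof}

\begin{definition}[multinormal sets]
A set $R\subset G^m$ is \emph{multinormal} if, whenever values are assigned to $m-1$ of the coordinates, the values of the remaining coordinate that give an element of $R$ form a normal subgroup of $G$.
\end{definition}

Since $\ncl{xy}\le\ncl x\,\ncl y$, Lemma \ref{lem:calculus} (1) shows that
\begin{equation}\label{eq:multinormal}
\{(x_1,\ldots,x_m)\in G^m:[\ncl{x_1},\ldots,\ncl{x_m},B_1,\ldots,B_s]\le F\}
\end{equation}
is multinormal for all $s\ge0$ and all normal subgroups $B_1,\ldots,B_s,F$. The most important example is
\[
\RR_k(G)=\{(x_1,\ldots,x_{k+1})\in G^{k+1}:[\ncl{x_1},\ldots,\ncl{x_{k+1}}]=1\}.
\]

Given a finitely supported measure $\lambda$ on $G$, write $\lambda^\Delta$ for the law of $x^{-1}y$, where $x$ and $y$ are independent with law $\lambda$. If $H\lhd G$ then $\lambda^\Delta(H)$ is the square of the $\ell^2$-norm of the image of $\lambda$ in $G/H$. The Cauchy--Schwarz and triangle inequalities therefore give
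\begin{equation}\label{eq:difference}
\lambda^\Delta(H)\ge\frac1{[G:H]}\qquad\text{and}\qquad(\lambda\ast\nu)^\Delta(H)\le\min\{\lambda^\Delta(H),\nu^\Delta(H)\}.
\end{equation}

\begin{definition}[density]
The \emph{density} of a set $R\subset G^m$ is
\[
\den(R)=\inf\,(\lambda_1^\Delta\times\cdots\times\lambda_m^\Delta)(R),
\]
the infimum being over all finitely supported measures $\lambda_1,\ldots,\lambda_m$ on $G$. We write $\nd^k(G)=\den(\RR_k(G))$.
\end{definition}

If $H$ is a subgroup of $G$ then $\RR_k(G)\cap H^{k+1}\subset\RR_k(H)$, and so
\begin{equation}\label{eq:subgroup}
\nd^k(H)\ge\nd^k(G).
\end{equation}

The proof of the next result is modelled on the induction used in \cite{shalev} and \cite[\S2]{mtvv}, which in turn uses an averaging argument of Neumann \cite{neumann}. In those papers one intersects all the subgroups of small index, and this is where the rank enters. We use the normal closure of a random element instead.

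\begin{prop}\label{prop:closures}
Let $\mu$ be a measure on $G$, and let $\alpha_0,\ldots,\alpha_{k+1}\in(0,1]$. Suppose that $\dc^k_\mu(G)\ge\alpha_{k+1}$, and that for $j=1,\ldots,k+1$ every subgroup $C$ with $\mu(C)\ge\alpha_j/2$ contains a normal subgroup of $G$ of index at most $\alpha_j/(2\alpha_{j-1})$. Then $\nd^k(G)\ge\alpha_0$.
\end{prop}
\begin{proof}
Fix finitely supported measures $\lambda_1,\ldots,\lambda_{k+1}$. Let $x_1,\ldots,x_{k+1},y_1,\ldots,y_{k+1}$ be independent, with $x_i$ of law $\mu$ and $y_i$ of law $\lambda_i^\Delta$. For $j=1,\ldots,k+1$ let $E_j$ be the event that
\[
\big[\,\ncl{[x_1,\ldots,x_j]},\ncl{y_{j+1}},\ldots,\ncl{y_{k+1}}\,\big]=1,
\]
and let $E_0$ be the event that $(y_1,\ldots,y_{k+1})\in\RR_k(G)$. We show by downward induction that $\Prob(E_j)\ge\alpha_j$. The case $j=k+1$ is a hypothesis, and the case $j=0$ is the conclusion.

Suppose that $j\ge1$ and $\Prob(E_j)\ge\alpha_j$. The set
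\[
Z=\{z\in G:[\ncl z,\ncl{y_{j+1}},\ldots,\ncl{y_{k+1}}]=1\}
\]
is a normal subgroup satisfying $[Z,\ncl{y_{j+1}},\ldots,\ncl{y_{k+1}}]=1$. If $j=1$ set $C=Z$. If $j\ge2$ set $u=[x_1,\ldots,x_{j-1}]$ and $C=\{x\in G:[u,x]\in Z\}$, which is the preimage of the centraliser of $uZ$ in $G/Z$. In both cases $C$ is a random subgroup independent of $(x_j,y_j)$, and $E_j$ is the event that $x_j\in C$. Thus $\E\,\mu(C)\ge\alpha_j$, and so $\mu(C)\ge\alpha_j/2$ with probability at least $\alpha_j/2$. By the hypothesis and \eqref{eq:difference}, it follows that
\[
\Prob(\ncl{y_j}\le C)\ge\frac{\alpha_j}2\cdot\frac{2\alpha_{j-1}}{\alpha_j}=\alpha_{j-1}.
\]
It remains to note that $\ncl{y_j}\le C$ implies $E_{j-1}$. This is clear if $j=1$. If $j\ge2$ it implies that $uZ$ lies in the centraliser of $\ncl{y_j}Z/Z$. That centraliser is normal, so $[\ncl u,\ncl{y_j}]\le Z$, as required.
\end{proof}

\begin{corollary}\label{cor:closures}
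If $M$ detects index uniformly at rate $\pi$ and $\dc_M^k(G)\ge\alpha>0$ then $\nd^k(G)\ge\delta$ for some $\delta=\delta(k,\pi,\alpha)>0$.
\end{corollary}
\begin{proof}
Set $\alpha_{k+1}=\alpha/2$. Given $\alpha_j$, choose $m_j\in\N$ with $\pi(1/m_j)\le\alpha_j/4$ and set $\alpha_{j-1}=\alpha_j/(2\cdot m_j!)$. For all large $n$, every subgroup $C$ with $\mu_n(C)\ge\alpha_j/2$ has index less than $m_j$, so that its normal core has index at most $m_j!$. Apply Proposition \ref{prop:closures} to $\mu_n$, for some such $n$ with $\dc^k_{\mu_n}(G)\ge\alpha/2$.
\end{proof}

\section{Dense multinormal sets}\label{sec:char}

In this section we prove Theorem \ref{thm:char}. The main point is the following result.

\begin{prop}\label{prop:large}
If $R\subset G^m$ is multinormal and $\den(R)\ge\delta>0$ then $R$ is $n$-large for some $n$ with $\log n=O_m(\log^m(2/\delta))$.
\end{prop}

As in \cite{neumann,es}, we consider the elements with a large fibre and show that they generate a subgroup in few steps. Since these elements form a union of normal subgroups, the number of steps is logarithmic.

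\begin{lemma}\label{lem:generation}
Let $X\subset G$ be a non-empty union of normal subgroups, and let $q\ge1$. Suppose that every sequence $g_1,\ldots,g_s$ with $g_i^{-1}g_j\notin X$ for all $i\ne j$ has length $s\le q$. Then $\langle X\rangle$ has index at most $q$, and each of its elements is a product of at most $2\log q+1$ elements of $X$.
\end{lemma}
\begin{proof}
The bound on the index is clear. Let $h\in\langle X\rangle$, and write $h=x_1\cdots x_r$ with $x_i\in X$ and $r$ minimal. For $S\subset\{1,\ldots,r\}$ let $x_S$ be the product, in order, of the $x_i$ with $i\in S$.

We claim that if $|S'\setminus S|\ge2$ then $z=x_S^{-1}x_{S'}$ is not in $X$. Indeed, let $N$ be the product of the $\ncl{x_i}$ with $i\notin S'\setminus S$. Both $h$ and $z$ are congruent to $x_{S'\setminus S}$ modulo $N$, so $h\in zN$. Every element of $N$ is a product of at most $r-2$ elements of $X$, so $z\in X$ would contradict the minimality of $r$.

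Since $X=X^{-1}$, the hypothesis now applies to the elements $x_S$ for which $S$ is a union of pairs $\{2i-1,2i\}$. This gives $2^{\lfloor r/2\rfloor}\le q$, as required.
\end{proof}

\begin{lemma}\label{lem:simultaneous}
Let $R^{(1)},\ldots,R^{(s)}\subset G^m$ be multinormal sets of density less than $\eps$. Then there are finitely supported measures $\lambda_1,\ldots,\lambda_m$ such that $(\lambda_1^\Delta\times\cdots\times\lambda_m^\Delta)(R^{(i)})<\eps$ for every $i$.
\end{lemma}
\begin{proof}
Choose measures $\lambda_{1,i},\ldots,\lambda_{m,i}$ that work for $R^{(i)}$, and set $\lambda_j=\lambda_{j,1}\ast\cdots\ast\lambda_{j,s}$. By \eqref{eq:difference} we have $\lambda_j^\Delta(H)\le\lambda_{j,i}^\Delta(H)$ for every $H\lhd G$. Replacing $\lambda_{j,i}$ by $\lambda_j$ in one coordinate at a time therefore never increases the measure of $R^{(i)}$.
\end{proof}

An immediate induction on $m$ shows that the intersection of an $n$-large subset and an $n'$-large subset of $G^m$ is $nn'$-large.

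\begin{proof}[Proof of Proposition \ref{prop:large}]
If $m=1$ then $R$ is a subgroup. If $\lambda$ is uniform on $s$ elements from distinct cosets then $\lambda^\Delta(R)=1/s$, so $[G:R]\le1/\delta$.

Now let $m\ge2$. The fibres $R_x$ are multinormal, and satisfy $R_x\cap R_y\subset R_{xy}$ and $R_x\subset R_z$ for $z\in\ncl x$. Moreover $R_1=G^{m-1}$. In particular,
\[
X=\{x\in G:\den(R_x)\ge\delta/2\}
\]
is a non-empty union of normal subgroups. Suppose that $g_1,\ldots,g_s$ satisfy $g_i^{-1}g_j\notin X$ for $i\ne j$. Let $\lambda_1$ be uniform on the $g_i$, and let $\lambda_2,\ldots,\lambda_m$ be given by applying Lemma \ref{lem:simultaneous} to the fibres over these elements $g_i^{-1}g_j$. Then
\[
\delta\le(\lambda_1^\Delta\times\cdots\times\lambda_m^\Delta)(R)\le\frac1s+\frac\delta2,
\]
and so $s\le2/\delta$. By Lemma \ref{lem:generation}, the subgroup $\langle X\rangle$ has index at most $2/\delta$, and for each $h\in\langle X\rangle$ the fibre $R_h$ contains an intersection of at most $3\log(2/\delta)$ fibres $R_x$ with $x\in X$. By induction these are $n'$-large with $\log n'=O_m(\log^{m-1}(2/\delta))$, and the proposition follows.
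\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Every element of $\RR_k(G)$ is a solution to $[x_1,\ldots,x_{k+1}]=1$, so (1) follows from Corollary \ref{cor:closures} and Proposition \ref{prop:large}. For (2), let $0<\eps<1/n$. For all large $i$, every subgroup of index at most $n$ has $\mu_i$-measure at least $1/n-\eps$. By induction on $m$, every $n$-large subset of $G^m$ then has measure at least $(1/n-\eps)^m$.
\end{proof}

For the proof of Corollary \ref{cor:bfc} we also need the following.

\begin{lemma}\label{lem:game.nd}
If $G$ is $k$-step nilpotent up to index $n$ then $\nd^k(G)\ge\delta$ for some $\delta=\delta(k,n)>0$.
\end{lemma}
\begin{proof}
Every finitely generated subgroup $H$ of $G$ is $k$-step nilpotent up to index $n$, and admits a sequence of measures that measures index uniformly by \cite[Theorem 1.11]{tointon}. Hence $\nd^k(H)\ge\delta(k,n)$ by Theorem \ref{thm:char} (2) and Corollary \ref{cor:closures}.

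Now let $\lambda_1,\ldots,\lambda_{k+1}$ be finitely supported measures on $G$, and set $\nu=\lambda_1^\Delta\times\cdots\times\lambda_{k+1}^\Delta$. The failure of a tuple to lie in $\RR_k(G)$ is witnessed by finitely many elements. There is therefore a finitely generated subgroup $H$, containing the supports of the $\lambda_i$, such that $\RR_k(G)$ and $\RR_k(H)$ agree on the support of $\nu$. Thus $\nu(\RR_k(G))\ge\delta$.
\end{proof}

\section{Independent families of normal subgroups}\label{sec:families}

In this section we prove the result from which the number $2k$ arises. We fix $k\in\N$ and a group $G$ with $\nd^k(G)\ge\delta>0$.

\begin{definition}[independent families]
Normal subgroups $K_1,\ldots,K_T$ of $G$ are \emph{$k$-independent} if $[K_{t_1},\ldots,K_{t_{k+1}}]=1$ whenever $t_1,\ldots,t_{k+1}$ are distinct. For $S\subset\{1,\ldots,T\}$ we write $K_S=\prod_{t\in S}K_t$.
\end{definition}

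\begin{prop}\label{prop:family}
Let $K_1,\ldots,K_T$ be $k$-independent normal subgroups of $G$.
\begin{enumerate}
\item All but $O_k(\log(2/\delta))$ of the $K_t$ are $2k$-step nilpotent.
\item There is a set $S$ of $O_k(\log(2/\delta))$ indices such that $\gamma_{2k}(K_t)\le\gamma_{2k}(K_S)$ for every $t$.
\end{enumerate}
\end{prop}

The idea is to show that a commutator of the $K_t$ vanishes by downward induction on the number $b$ of distinct indices that it involves. We regroup its entries so that they are linked together by shared indices, which reduces the number of entries by $b-1\le k-1$. A commutator of weight $2k+1$ is thus left with at least $k+2$ entries, and the lemma in the next subsection shows that there cannot be many disjoint non-trivial commutators of this kind.

\subsection{Diagonal systems}

The following lemma is an analogue of the fact that a long diagonal tensor has large analytic rank (see Lovett \cite{lovett}).

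\begin{lemma}\label{lem:diagonal}
Let $m\ge k+1$, and let $U_{j,i}$ and $F_i$ be normal subgroups of $G$ for $1\le j\le m$ and $1\le i\le n$. Suppose that for each $i$ the following conditions hold:
\begin{enumerate}
\item[(a)] $[U_{1,i},\ldots,U_{m,i}]\not\le F_i$;
\item[(b)] $[U_{1,i_1},\ldots,U_{m,i_m}]\le F_i$ whenever $i_1,\ldots,i_m$ are not all equal;
\item[(c)] if $m=k+1$ then $[U_{1,i'},\ldots,U_{m,i'}]\le F_i$ for all $i'<i$.
\end{enumerate}
Then $n\le2^{k+1}\log(1/\delta)$.
\end{lemma}

In proving this we use a simple observation about multinormal sets.

\begin{lemma}\label{lem:unique}
Let $R\subset G^s$ be multinormal, and let $y_j=v_{j,1}\cdots v_{j,n}$ for $j=1,\ldots,s$. If there is exactly one choice of $(i_1,\ldots,i_s)$ for which $(v_{1,i_1},\ldots,v_{s,i_s})\notin R$, then $(y_1,\ldots,y_s)\notin R$.
\end{lemma}
\begin{proof}
A product lies in a subgroup if all of its factors do, and lies outside it if exactly one factor lies outside it. By induction on $j$, there is therefore exactly one choice of $(i_{j+1},\ldots,i_s)$ for which $(y_1,\ldots,y_j,v_{j+1,i_{j+1}},\ldots,v_{s,i_s})\notin R$.
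\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diagonal}]
By (a) and Lemma \ref{lem:calculus} (1) we may choose $u_{j,i}\in U_{j,i}$ such that $[\ncl{u_{1,i}},\ldots,\ncl{u_{m,i}}]\not\le F_i$. For $j\le k+1$ let
\[
y_j=\big(u_{j,1}^{e_{j,1}}\cdots u_{j,n}^{e_{j,n}}\big)^{-1}\big(u_{j,1}^{f_{j,1}}\cdots u_{j,n}^{f_{j,n}}\big),
\]
where the exponents are chosen independently and uniformly from $\{0,1\}$. By definition of $\nd^k(G)$, we have $(y_1,\ldots,y_{k+1})\in\RR_k(G)$ with probability at least $\delta$.

Call an index $i$ \emph{full} if $e_{j,i}\ne f_{j,i}$ for every $j\le k+1$. We claim that if some index is full then $(y_1,\ldots,y_{k+1})\notin\RR_k(G)$. This gives $\delta\le(1-2^{-k-1})^n$, and hence the lemma.

Repeated use of the identity $(au^e)^{-1}(a'u^f)=(a^{-1}a')^{u^e}u^{f-e}$ shows that $y_j=v_{j,1}\cdots v_{j,n}$, where $v_{j,i}$ is a conjugate of $u_{j,i}^{f_{j,i}-e_{j,i}}$. Thus $\ncl{v_{j,i}}=\ncl{u_{j,i}}$ if $e_{j,i}\ne f_{j,i}$, and $v_{j,i}=1$ otherwise. Let $i$ be the largest full index, and set
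\[
R=\{(z_1,\ldots,z_{k+1})\in G^{k+1}:[\ncl{z_1},\ldots,\ncl{z_{k+1}},\ncl{u_{k+2,i}},\ldots,\ncl{u_{m,i}}]\le F_i\}.
\]
This set is of the form \eqref{eq:multinormal} and contains $\RR_k(G)$. It does not contain $(v_{1,i},\ldots,v_{k+1,i})$. Every other tuple $(v_{1,i_1},\ldots,v_{k+1,i_{k+1}})$ lies in $R$ by (b), unless $m=k+1$ and the $i_j$ are all equal to some $i'\ne i$. In that case the tuple lies in $R$ by (c) if $i'<i$, and because one of its entries is trivial if $i'>i$. Lemma \ref{lem:unique} now shows that $(y_1,\ldots,y_{k+1})\notin R$, proving the claim.
\end{proof}

\subsection{Regrouping commutators}

By a \emph{pattern} of weight $N$ on $b$ letters we mean a list $\bfw=(w_1,\ldots,w_m)$ of formal commutators in the letters $1,\ldots,b$, in which every letter occurs and the total number of occurrences of letters is $N$. The $w_j$ may be bracketed arbitrarily, and may be single letters. We call $m$ the \emph{length} of $\bfw$. The \emph{graph} of $\bfw$ has vertices $1,\ldots,m$, with $j$ and $j'$ adjacent when $w_j$ and $w_{j'}$ have a letter in common. We call $\bfw$ \emph{connected} if its graph is connected.

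Given a map $\tau:\{1,\ldots,b\}\to\{1,\ldots,T\}$, write $w_j(\tau)$ for the normal subgroup obtained from $w_j$ by substituting $K_{\tau(a)}$ for each letter $a$, and write $\bfw(\tau)=[w_1(\tau),\ldots,w_m(\tau)]$.

\begin{lemma}\label{lem:regroup}
Let $\bfw$ be a pattern of length $m$ whose graph has $c$ components. Then $\bfw(\tau)$ is contained in the product of the subgroups $\bfw'(\tau)$, where $\bfw'$ ranges over the connected patterns of length $m-c+1$ with the same weight and letters as $\bfw$.
\end{lemma}
\begin{proof}
If $c=1$ there is nothing to prove. Otherwise, let $j$ be the least vertex outside the component of $1$. We use induction on $c$, and for fixed $c$ induction on $j$.

Let $\bfw^\flat$ be obtained from $\bfw$ by replacing the two entries $w_{j-1},w_j$ with the single entry $[w_{j-1},w_j]$. It has length $m-1$ and $c-1$ components, so the induction hypothesis applies to it. If $j=2$ then $\bfw(\tau)=\bfw^\flat(\tau)$, and we are done. If $j>2$, let $\bfw^\sharp$ be obtained from $\bfw$ by exchanging $w_{j-1}$ and $w_j$. This leaves $m$ and $c$ unchanged and reduces $j$ by $1$, so the induction hypothesis also applies to $\bfw^\sharp$. Finally, $\bfw(\tau)\le\bfw^\sharp(\tau)\bfw^\flat(\tau)$ by Lemma \ref{lem:calculus} (1) and (2).
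\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
We prove the two parts together. For (1), set $N=2k+1$ and $F(S)=1$ for every set $S$ of indices. For (2), set $N=2k$ and $F(S)=\gamma_{2k}(K_S)$. For $b=k+1,k,\ldots,1$ we construct a set $S_b$ of $O_k(\log(2/\delta))$ indices such that
\begin{equation}\label{eq:induction}
[K_{t_1},\ldots,K_{t_N}]\le F(S_b)\quad\text{whenever $t_1,\ldots,t_N\notin S_b$ take at least $b$ distinct values.}
\end{equation}
The case $b=1$ gives $\gamma_N(K_t)\le F(S_1)$ for $t\notin S_1$, and hence the proposition, since the inclusion in (2) is trivial for $t\in S_1$. By $k$-independence and Lemma \ref{lem:calculus} (3) we may take $S_{k+1}=\varnothing$.

Let $b\le k$, and suppose that $S_{b+1}$ has been constructed. Set $m=N-b+1$, noting that $m\ge k+1$, with equality only if $N=2k$. Let $\bfw$ be a connected pattern of length $m$ and weight $N$ on $b$ letters. Choose a sequence $\tau_1,\ldots,\tau_n$ of injections from $\{1,\ldots,b\}$ to $\{1,\ldots,T\}\setminus S_{b+1}$, with pairwise disjoint images, such that
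\[
\bfw(\tau_i)\not\le F_i:=F(S_{b+1}\cup\im\tau_1\cup\cdots\cup\im\tau_{i-1})
\]
for each $i$, and such that the sequence cannot be extended. It may be empty.

We check that the subgroups $U_{j,i}=w_j(\tau_i)$ satisfy the hypotheses of Lemma \ref{lem:diagonal}. Condition (a) holds by construction. If $m=k+1$ then $N=2k$, so (c) follows from Lemma \ref{lem:calculus} (4) and the definition of $F$. For (b), suppose that $i_1,\ldots,i_m$ are not all equal. Since $\bfw$ is connected, there are $j,j'$ with $i_j\ne i_{j'}$ such that $w_j$ and $w_{j'}$ share a letter. Every letter occurs in $\bfw$ and the map $(i,a)\mapsto\tau_i(a)$ is injective, so
\[
[w_1(\tau_{i_1}),\ldots,w_m(\tau_{i_m})]
\]
is a commutator of weight $N$ in subgroups $K_t$ with $t\notin S_{b+1}$, involving at least $b+1$ distinct indices. By Lemma \ref{lem:calculus} (4) and the induction hypothesis, it is contained in $F(S_{b+1})\le F_i$. Lemma \ref{lem:diagonal} therefore gives $n\le2^{k+1}\log(1/\delta)$.

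Do this separately for each of the $O_k(1)$ choices of $\bfw$, and let $S_b$ be the union of $S_{b+1}$ and the images of all the injections chosen. Since none of the sequences can be extended, we have $\bfw(\tau)\le F(S_b)$ for every such $\bfw$ and every injection $\tau$ whose image avoids $S_b$.

Now suppose that $t_1,\ldots,t_N\notin S_b$. If they take more than $b$ values then \eqref{eq:induction} holds by induction. If they take exactly $b$ values then $[K_{t_1},\ldots,K_{t_N}]=\bfw_0(\tau)$, where $\tau$ is an injection avoiding $S_b$ and $\bfw_0$ is a pattern consisting of $N$ single letters. The graph of $\bfw_0$ has $b$ components, so \eqref{eq:induction} follows from Lemma \ref{lem:regroup}.
\end{proof}

\section{Nilpotent subgroups of bounded index}\label{sec:structure}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:bfc}. Both are consequences of the following result.

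\begin{theorem}\label{thm:nd}
Let $G$ be a group with $\nd^k(G)\ge\delta>0$. Then $G$ has a $2k$-step nilpotent subgroup $\Gamma$ such that $[G:\Gamma]$ and $|\gamma_{2k}(\Gamma)|$ are at most $\exp(O_k(\log^{O_k(1)}(2/\delta)))$.
\end{theorem}

We write $L=\log(2/\delta)$. Our first task is to produce $k$-independent families.

\begin{lemma}\label{lem:strategy}
Let $G$ be a group with $\nd^k(G)\ge\delta$. There is a number $n$ with $\log n=O_k(L^{k+1})$ such that $G$ is $k$-step nilpotent up to index $n$, and such that to each finite set $Y\subset G$ one can assign a subgroup $H(Y)$ of index at most $n^{(|Y|+1)^k}$ with the following property. If $Y_1,\ldots,Y_T$ are finite sets with
\begin{equation}\label{eq:admissible}
Y_t\subset H(Y_1\cup\cdots\cup Y_{t-1})\qquad\text{for every $t$,}
\end{equation}
then the normal closures $K_1,\ldots,K_T$ of $Y_1,\ldots,Y_T$ are $k$-independent.
\end{lemma}
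\begin{proof}
Each set obtained from $\RR_k(G)$ by permuting the coordinates is multinormal and has density at least $\delta$. By Proposition \ref{prop:large}, the intersection $R$ of these $(k+1)!$ sets is $n$-large with $\log n=O_k(L^{k+1})$. This gives the first assertion. It also means that for $0\le j\le k$ and $x_1,\ldots,x_j\in G$ we may choose a subgroup $H_{x_1,\ldots,x_j}$ of index at most $n$, in such a way that $(x_1,\ldots,x_{k+1})\in R$ whenever $x_{j+1}\in H_{x_1,\ldots,x_j}$ for all $j$. Let $H(Y)$ be the intersection of the $H_{x_1,\ldots,x_j}$ with $0\le j\le k$ and $x_1,\ldots,x_j\in Y$. There are at most $(|Y|+1)^k$ of these.

If \eqref{eq:admissible} holds, $t_1<\cdots<t_{k+1}$ and $x_j\in Y_{t_j}$, then $(x_1,\ldots,x_{k+1})\in R$. The simple commutator of $\ncl{x_1},\ldots,\ncl{x_{k+1}}$ is therefore trivial in every order, and the lemma follows from Lemma \ref{lem:calculus} (1).
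\end{proof}

\begin{lemma}\label{lem:top}
Suppose that $G$ is $2k$-step nilpotent, and is $k$-step nilpotent up to index $n$. If $K$ is the normal closure of a set of $s$ elements then $|\gamma_{2k}(K)|\le n^{(k+1)s^{2k}}$.
\end{lemma}
\begin{proof}
The map $(x_1,\ldots,x_{2k})\mapsto[x_1,\ldots,x_{2k}]$ takes central values and is a homomorphism in each variable. Hence $\gamma_{2k}(K)$ is abelian and is generated by $s^{2k}$ of its values. A subgroup of index at most $n$ contains a power $x^e$, with $1\le e\le n$, of any given element $x$. Given $x_1,\ldots,x_{2k}$, we may therefore choose positive integers $e_1,\ldots,e_{k+1}\le n$ in turn so that $[x_1^{e_1},\ldots,x_{k+1}^{e_{k+1}}]=1$. The order of $[x_1,\ldots,x_{2k}]$ then divides $e_1\cdots e_{k+1}\le n^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nd}]
Apply Lemma \ref{lem:strategy} to $G$, and construct sets $Y_1,Y_2,\ldots$ as follows. If $H(Y_1\cup\cdots\cup Y_{t-1})$ is $2k$-step nilpotent, stop. If not, let $Y_t$ be the set of entries of a non-trivial simple commutator of weight $2k+1$ in this subgroup. The normal closures of the $Y_t$ are $k$-independent and none is $2k$-step nilpotent, so by Proposition \ref{prop:family} (1) the process stops after $O_k(L)$ steps. We obtain a $2k$-step nilpotent subgroup $G_1$ with $\log[G:G_1]=O_k(L^{2k+1})$.

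By \eqref{eq:subgroup} we have $\nd^k(G_1)\ge\delta$. From now on we take all normal closures in $G_1$, and let $n$ and $H(\cdot)$ be given by applying Lemma \ref{lem:strategy} to $G_1$. We construct new sets $Y_1,Y_2,\ldots$, with normal closures $K_1,K_2,\ldots$, stopping as soon as
\begin{equation}\label{eq:stop}
\gamma_{2k}(H(Y_1\cup\cdots\cup Y_{t-1}))\le\gamma_{2k}(K_1\cdots K_{t-1}).
\end{equation}
If \eqref{eq:stop} fails, we choose a set $Y_t\subset H(Y_1\cup\cdots\cup Y_{t-1})$ of at most $2k$ elements such that $\gamma_{2k}(K_t)\not\le\gamma_{2k}(K_1\cdots K_{t-1})$.

Suppose that $Y_1,\ldots,Y_T$ have been chosen, and let $S$ be given by Proposition \ref{prop:family} (2). The products $\gamma_{2k}(K_1)\cdots\gamma_{2k}(K_t)$, for $t=0,\ldots,T$, form a strictly increasing chain of subgroups of $\gamma_{2k}(K_S)$. Lemma \ref{lem:top} therefore gives
\[
T\le\log|\gamma_{2k}(K_S)|\le(k+1)(2k|S|)^{2k}\log n=O_k(L^{3k+1}).
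\]
Thus the process stops, and the union $Y$ of the sets chosen has size $O_k(L^{3k+1})$. The subgroup $\Gamma=H(Y)$ has index at most $n^{(|Y|+1)^k}$ in $G_1$, and satisfies $|\gamma_{2k}(\Gamma)|\le n^{(k+1)|Y|^{2k}}$ by \eqref{eq:stop} and Lemma \ref{lem:top}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:bfc}]
Corollary \ref{cor:closures} and Lemma \ref{lem:game.nd}, respectively, give a lower bound on $\nd^k(G)$. Apply Theorem \ref{thm:nd} and pass to the normal core of the resulting subgroup. For the last sentence of Corollary \ref{cor:bfc}, note that such a group is $k$-step nilpotent up to index $n$: we leave $x_1,\ldots,x_k$ unrestricted and require $x_{k+1}$ to centralise $[x_1,\ldots,x_k]$.
\end{proof}

\section{Bounds for finite groups}\label{sec:bounds}

In this section we prove Theorem \ref{thm:quasi}. The bounds in Theorem \ref{thm:nd} are already of the right form, so our task is to remove the factorials from the proof of Corollary \ref{cor:closures}. We do this by first passing to a subgroup in which normal cores are large.

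\begin{prop}\label{prop:regular}
Let $G$ be a finite group with $\dc^k(G)\ge\alpha>0$, and let $m\ge2$. Then $G$ has a subgroup $G_*$, with $\dc^k(G_*)\ge\alpha$ and $\log[G:G_*]=O_k(\log^{2k+4}(m/\alpha))$, such that every transitive action of $G_*$ of degree at most $m$ has $k$-step nilpotent image.
\end{prop}

\subsection{Subgroups, quotients and permutation groups}

In this section a \emph{solution} is a tuple satisfying $[x_1,\ldots,x_{k+1}]=1$. We quote the following results.

\begin{theorem}[{\cite[Lemma 6.2 \& Theorem 1.21]{mtvv}, \cite[Theorem 5.1]{erl}}]\label{thm:quoted}
Let $G$ be a finite group and let $N\lhd G$.
\begin{enumerate}
\item The proportion of solutions in each coset of $N^{k+1}$ in $G^{k+1}$ is at most $\dc^k(N)$.
\item We have $\dc^k(G)\le\dc^k(N)\dc^k(G/N)$.
\item If $G$ is not $k$-step nilpotent then $\dc^k(G)\le1-3\cdot2^{-k-2}$.
\end{enumerate}
\end{theorem}

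\begin{theorem}[Mar\'oti; a weak form of {\cite[Theorem 1.1]{maroti}}]\label{thm:maroti}
Let $m\ge2$, and let $Q$ be a primitive permutation group of degree at most $m$. Then either $\log|Q|=O(\log^2m)$, or $\Alt(d)^s\le Q\le\Sym(d)\wr\Sym(s)$ for some $d\ge5$ and $1\le s\le\log m$.
\end{theorem}

\begin{lemma}\label{lem:monotone}
If $H$ is a subgroup of a finite group $G$ then $\dc^k(H)\ge\dc^k(G)$.
\end{lemma}
\begin{proof}
A function $\psi:G\to\mathbb R$ is positive definite if the matrix $(\psi(hg^{-1}))_{g,h}$ is symmetric and positive semidefinite. Such a function has the form $\langle\rho(g)\xi,\xi\rangle$ with $\rho$ unitary, and its mean over a subgroup is the squared norm of the projection of $\xi$ to the fixed space of that subgroup. Its mean over $G$ is therefore at most its mean over $H$.

Let $\phi_j^G(x)$ be the probability that $[x,g_1,\ldots,g_j]=1$ for uniform $g_1,\ldots,g_j\in G$. Thus $\phi_0^G$ is the indicator function of the identity and $\phi^G_{j+1}(x)=\E_{g\in G}\,\phi^G_j([x,g])$. If $\phi$ is a positive definite class function then
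\[
\phi([x,hg^{-1}])=\phi(x^h(x^g)^{-1})\qquad\text{and}\qquad\phi([x,g])=\phi([g,x]),
\]
so $\phi([x,g])$ is positive definite in each of $g$ and $x$. By induction, each $\phi_j^G$ is a positive definite class function, and for $x\in H$ we have
\[
\phi_{j+1}^G(x)\le\E_{h\in H}\,\phi_j^G([x,h])\le\E_{h\in H}\,\phi_j^H([x,h])=\phi^H_{j+1}(x).
\]
Hence $\dc^k(G)=\E_{x\in G}\,\phi_k^G(x)\le\E_{x\in H}\,\phi_k^G(x)\le\dc^k(H)$.
\end{proof}

\begin{lemma}\label{lem:primitive}
Let $m\ge2$, and let $N$ be a normal subgroup of a primitive group $Q$ of degree at most $m$. If $\dc^k(N)\ge\alpha$ then $\log|N|=O_k(\log^3(m/\alpha))$.
\end{lemma}
\begin{proof}
We may assume that $N\ne1$ and that the second case of Theorem \ref{thm:maroti} holds. As $\Alt(d)^s$ has trivial centraliser in $Q$, it meets $N$ in a non-trivial normal subgroup. Thus $N$ contains a copy of $\Alt(d)$, and hence of $\Alt(4)^{\lfloor d/4\rfloor}$. Lemma \ref{lem:monotone} gives $\alpha\le\dc^k(\Alt(4))^{\lfloor d/4\rfloor}$, so $d=O_k(\log(2/\alpha))$. The lemma follows since $|Q|\le d!^s\,s!$.
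\end{proof}

For $m\ge2$ we set $r(m)=\lceil3\log(4km)\rceil$ and $\kappa(m)=m^{k\,r(m)^{k-1}}$, so that $\log\kappa(m)=O_k(\log^km)$.

\begin{lemma}\label{lem:transitive}
Let $P$ be a transitive permutation group of degree at most $m$, and let $r=r(m)$.
\begin{enumerate}
\item With probability at least $1-1/(4k)$, the subgroup generated by $r$ independent uniform elements of $P$ is transitive.
\item Suppose that each of $Y_1,\ldots,Y_k\subset P$ has size at most $r$ and generates a transitive subgroup. Then at most $\kappa(m)$ elements $x\in P$ satisfy $[x,y_1,\ldots,y_k]=1$ for all $y_1\in Y_1,\ldots,y_k\in Y_k$.
\end{enumerate}
In particular, if $P$ is $k$-step nilpotent then $|P|\le\kappa(m)$.
\end{lemma}
\begin{proof}
For (1), add the generators one at a time, and call an orbit of the current subgroup \emph{small} if it contains at most half of the points. A small orbit is preserved by the next generator with probability at most $\frac12$. Each new small orbit is either a preserved small orbit or a union of at least two unpreserved ones. The expected number of small orbits is therefore multiplied by at most $\frac34$ at each step, and ends up at most $(\frac34)^rm\le1/(4k)$. A group with no small orbit is transitive.

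For (2), the commutators $[x,y]$ with $y\in Y_1$ determine $x$ up to a coset of the centraliser of $\langle Y_1\rangle$, and the centraliser of a transitive group has order at most $m$. By induction on $k$, the number of $x$ in question is therefore at most $m^{1+r+\cdots+r^{k-1}}$.
\end{proof}

\subsection{Passing to a subgroup with large cores}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Set $\ell=\log(m/\alpha)$, $r=r(m)$, $\eps=2^{-k-3}r^{-k}$ and $\Lambda=2^{C\ell^{k+3}}$, where $C=C(k)$ is a large constant. Starting from $G$, pass for as long as possible to a subgroup of index at most $\Lambda$ whose value of $\dc^k$ is greater by a factor of more than $1+\eps$. After $O(\ell/\eps)$ steps this ends at a subgroup $G_*$, which satisfies $\beta:=\dc^k(G_*)\ge\alpha$ and has index of the required size. We claim that it has the following property.
\begin{itemize}
\item[($\ast$)] If $P$ is a quotient of $G_*$ and $V\lhd P$ has index at most $\Lambda$, then the proportion of solutions exceeds $\alpha/2$ in all but a proportion $2\eps$ of the cosets of $V^{k+1}$ in $P^{k+1}$.
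\end{itemize}
Since solutions project to solutions, it is enough to check this for $P=G_*$. The proportions of solutions in the various cosets then have mean $\beta$, and by Theorem \ref{thm:quoted} (1) each is at most $\dc^k(V)\le(1+\eps)\beta$. If a proportion $\theta$ of them are at most $\beta/2$ then $1\le(1+\eps)(1-\theta)+\theta/2$, so $\theta\le2\eps$, as claimed.

Taking $V=1$ in ($\ast$) and using Theorem \ref{thm:quoted} (3), we see that every quotient of $G_*$ of order at most $\Lambda$ is $k$-step nilpotent. Let $P$ be the image of a transitive action of $G_*$ of degree at most $m$. We show that $|P|\le\Lambda$ by induction on the degree, which we may assume is greater than $1$. The implied constants in what follows do not depend on $C$.

We first find a large abelian normal subgroup of $P$. Take a system of blocks that are minimal subject to having more than one point, allowing the system with a single block, and let $N$ be the kernel of the action of $P$ on the set of blocks. By induction $P/N$ is $k$-step nilpotent, so $[P:N]\le\kappa(m)$ by Lemma \ref{lem:transitive}. The stabiliser of a block $B$ induces a primitive group on $B$, in which the group $N^B$ induced by $N$ is normal. Since $\dc^k(N^B)\ge\dc^k(N)\ge\dc^k(P)\ge\alpha$, Lemma \ref{lem:primitive} gives $\log|N^B|=O_k(\ell^3)$.

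Set $N_0=N$. If $N_i$ is not $k$-step nilpotent then neither is $N_i^B$ for some block $B$, and we let $N_{i+1}$ be the kernel of the action of $N_i$ on that block. Each $N_i$ is normal in $N$, and by Theorem \ref{thm:quoted} (2) and (3) the process stops after $O_k(\ell)$ steps. The Fitting subgroup $V$ of $N$ therefore satisfies $\log[N:V]=O_k(\ell^4)$, and so
\begin{equation}\label{eq:index.V}
\log[P:V]=O_k(\ell^{k+3}).
\end{equation}
Now $V\lhd P$, so each $V^B$ is a nilpotent normal subgroup of a primitive group. If it is non-trivial then its centre is transitive and abelian, and hence self-centralising. Thus each $V^B$ is abelian, and so $V$ is abelian.

We now bound $|V|$. For $g=(g_2,\ldots,g_{k+1})\in P^k$, the map $\partial_g(v)=[v,g_2,\ldots,g_{k+1}]$ is an endomorphism of $V$ that depends only on the cosets $g_iV$. Given $x_1,\ldots,x_{k+1}\in P$, set $a_1=1$, $a_{j+1}=a_j[x_1,\ldots,x_j]$ and $g_{j+1}=a_jx_{j+1}a_j^{-1}$. As in \cite[Lemma 6.5]{mtvv}, repeated use of the identity $[ab,c]=[a,c]^b[b,c]$ gives
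\[
[vx_1,x_2,\ldots,x_{k+1}]=\partial_g(v)^{a_{k+1}}[x_1,\ldots,x_{k+1}]\qquad(v\in V).
\]
The proportion of solutions in the coset of $V^{k+1}$ containing $(x_1,\ldots,x_{k+1})$ is therefore at most $1/|\partial_g(V)|$. Moreover, $a_j$ depends only on $x_1,\ldots,x_{j-1}$, so if $(x_1,\ldots,x_{k+1})$ is uniform in $P^{k+1}$ then $g$ is uniform in $P^k$. If $C$ is large enough then \eqref{eq:index.V} allows us to apply ($\ast$), and we conclude that $|\partial_g(V)|\le2/\alpha$ for all but a proportion $2\eps$ of $g\in P^k$.

Let each of $Y_1,\ldots,Y_k$ consist of $r$ uniform elements of $P$, all chosen independently. By Lemma \ref{lem:transitive} (1), with probability at least $1-\frac14-2\eps r^k>0$ each $Y_j$ generates a transitive group and $|\partial_g(V)|\le2/\alpha$ for every $g\in Y_1\times\cdots\times Y_k$. The common kernel of these maps $\partial_g$ then has index at most $(2/\alpha)^{r^k}$ in $V$, and has order at most $\kappa(m)$ by Lemma \ref{lem:transitive} (2). Hence $\log|V|=O_k(\ell^{k+1})$. Together with \eqref{eq:index.V} this gives $|P|\le\Lambda$, provided that $C$ is large enough.
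\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quasi}]
Suppose first that $G$ is finite and $\dc^k(G)\ge\alpha$. Set $\alpha_{k+1}=\alpha$ and $\alpha_{j-1}=\alpha_j/(2\kappa(2/\alpha_j))$, so that $\log(2/\alpha_0)=O_k(\log^{O_k(1)}(2/\alpha))$. Let $G_*$ be given by Proposition \ref{prop:regular} with $m=2/\alpha_0$. By Lemma \ref{lem:transitive}, if a subgroup of $G_*$ has index at most $2/\alpha_j$ then its normal core in $G_*$ has index at most $\kappa(2/\alpha_j)$. Proposition \ref{prop:closures}, applied to the uniform measure, therefore gives $\nd^k(G_*)\ge\alpha_0$, and the result follows from Theorem \ref{thm:nd}. Write $D=D(k,\alpha)$ for the bound obtained.

In general, $G$ is finitely generated and virtually nilpotent by Theorem \ref{thm:main}, and so has a descending chain $(N_i)$ of finite-index normal subgroups with trivial intersection. The images of the measures $\mu_n$ in $G/N_i$ converge to the uniform measure, so $\dc^k(G/N_i)\ge\alpha$. For each $i$ there is thus a subgroup $\Gamma_i$ of index at most $D$ in $G$ such that $\gamma_{2k+1}(\Gamma_i)\le N_i$ and $|\gamma_{2k}(\Gamma_i)N_i/N_i|\le D$. Since $G$ has only finitely many subgroups of index at most $D$, some subgroup $\Gamma$ is equal to $\Gamma_i$ for infinitely many $i$, and this subgroup has the required properties.
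\end{proof}

\section{Optimality of the step}\label{sec:sharp}

Here we prove Proposition \ref{prop:sharp}. As in the example given by Eberhard and Shumyatsky for $k=2$ \cite[\S2]{es}, our group has the form $1+A$ for a nilpotent algebra $A$ built from a bilinear form.

\subsection{The construction}

Let $V=\Fp^d$, with its standard bilinear form $\langle\cdot,\cdot\rangle$. For $0\le i\le2k$ set $W_i=V^{\otimes\min\{i,2k-i\}}$, and let $W=W_0\oplus\cdots\oplus W_{2k}$. Endomorphisms of $W$ act on the right. For $v\in V$ and $1\le i\le2k$, let $a_i(v)$ be the endomorphism that vanishes on $W_j$ for $j\ne i-1$, and maps $W_{i-1}$ to $W_i$ by
\[
w\mapsto w\otimes v\quad\text{if $i\le k$},\qquad\qquad u\otimes w\mapsto\langle u,v\rangle w\quad(u\in V)\quad\text{if $i>k$}.
\]
Thus the first $k$ maps add vectors to the back of a queue, and the last $k$ remove them from the front. The vector added by $a_t$ is the one removed by $a_{t+k}$. If $i<t$ and $t+k\le j$, the vectors $v_t$ and $v_{t+k}$ therefore enter the product
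\begin{equation}\label{eq:product}
a_{i+1}(v_{i+1})\cdots a_j(v_j)
\end{equation}
only through the scalar factor $\langle v_t,v_{t+k}\rangle$.

For $0\le i<j\le2k$, let $\theta_{ij}$ be the linear map on $V^{\otimes(j-i)}$ that sends $v_{i+1}\otimes\cdots\otimes v_j$ to \eqref{eq:product}, and let $A_{ij}$ be its image. Then $A=\bigoplus_{i<j}A_{ij}$ is an algebra with $A^{2k+1}=0$, and $G=1+A$ is a finite $p$-group. Proposition \ref{prop:sharp} follows from the next two lemmas.

\subsection{Properties of the construction}

\begin{lemma}
We have $\dc^k(G)\ge p^{-O_k(1)}$.
\end{lemma}
\begin{proof}
Fix $0\le i_0<\cdots<i_{k+1}\le2k$, and consider a product
\begin{equation}\label{eq:blocks}
\theta_{i_0i_1}(\xi_1)\,\theta_{i_1i_2}(\xi_2)\cdots\theta_{i_ki_{k+1}}(\xi_{k+1}).
\end{equation}
Let $I_j=\{i_{j-1}+1,\ldots,i_j\}$ for $1\le j\le k+1$, and let $I_0$ be the rest of $\{1,\ldots,2k\}$, which may be empty. Form a multigraph on $\{0,\ldots,k+1\}$ by joining, for each $t\le k$, the index of the set containing $t$ to the index of the set containing $t+k$. This has $k+2$ vertices and only $k$ edges, so it has a component $J$ that does not contain $0$. The set $\bigcup_{j\in J}I_j$ is a non-empty union of pairs $\{t,t+k\}$, and the product of the corresponding factors $\langle v_t,v_{t+k}\rangle$ defines a scalar multilinear form $f$ in $(\xi_j)_{j\in J}$. The product \eqref{eq:blocks} is equal to $f$ times a multilinear function of the remaining $\xi_j$, since this is true for pure tensors. In particular, it vanishes whenever $f$ does.

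We may generate independent uniform elements $x_1,\ldots,x_{k+1}$ of $A$ by setting $x_s=\sum_{i<j}\theta_{ij}(\xi^{(s)}_{ij})$, with the tensors $\xi_{ij}^{(s)}$ independent and uniform. Each of the $(k+1)^{k+1}$ products $x_{s_1}\cdots x_{s_{k+1}}$ is a sum of $O_k(1)$ terms of the form \eqref{eq:blocks}. These products therefore all vanish on the common zero set of $O_k(1)$ polynomials in the coordinates of the $\xi^{(s)}_{ij}$, each of degree at most $k+1$ and without constant term.

Warning's second theorem \cite{warning} states that if polynomials over $\Fp$ whose degrees sum to $e$ have a common zero, then their common zeros make up a proportion at least $p^{-e}$ of all points. With probability at least $p^{-O_k(1)}$, therefore, the subalgebra $B$ generated by $x_1,\ldots,x_{k+1}$ satisfies $B^{k+1}=0$. In that case $1+B$ is $k$-step nilpotent, and so $[1+x_1,\ldots,1+x_{k+1}]=1$.
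\end{proof}

\begin{lemma}
If $H$ is a subgroup of $G$ of index less than $p^{d/2}$ then $\gamma_{2k}(H)\ne1$.
\end{lemma}
\begin{proof}
The map $1+x\mapsto x+A^2$ is a homomorphism from $G$ onto $A/A^2$, under which the image of $H$ is a subspace of codimension less than $d/2$. For each $i$, the vectors $v$ for which $a_i(v)+A^2$ lies in this image therefore form a subspace $U_i$ of $V$ of dimension greater than $d/2$. Two such subspaces cannot be orthogonal, so we may choose $v_i\in U_i$ with $\langle v_t,v_{t+k}\rangle\ne0$ for every $t\le k$. Choose $h_i\in H$ with $h_i\equiv1+a_i(v_i)$ modulo $A^2$.

For $x\in A^i$ and $y\in A$ we have $[1+x,1+y]\equiv1+xy-yx$ modulo $A^{i+2}$. Since $a_j(v_j)a_1(v_1)=0$ for every $j$, and $A^{2k+1}=0$, it follows that
\[
[h_1,\ldots,h_{2k}]=1+a_1(v_1)\cdots a_{2k}(v_{2k}).
\]
The product on the right maps $W_0=\Fp$ to $W_{2k}=\Fp$ by multiplication by $\prod_{t\le k}\langle v_t,v_{t+k}\rangle\ne0$.
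\end{proof}

\section{Compact groups}\label{sec:compact}

In this final section we prove Theorem \ref{thm:compact}. We again follow the induction of \cite{shalev,mtvv}, this time using compactness to reduce to finitely many centralisers.

\begin{lemma}\label{lem:locally.constant}
Let $G$ be a compact Hausdorff group and let $n\in\N$. The map $g\mapsto C_G(g)$ is locally constant on the set $X_n=\{g\in G:[G:C_G(g)]=n\}$.
\end{lemma}
\begin{proof}
Let $g\in X_n$. The subgroup $C=C_G(g)$ is closed and of finite index, and hence open. The set $\{(h,y)\in G\times(G\setminus C):[h,y]=1\}$ is therefore compact, and so is its projection to the first coordinate. The complement of this projection is an open neighbourhood of $g$ on which $C_G(h)\le C$. For $h\in X_n$ this inclusion is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
We use induction on $k\ge0$. When $k=0$ the hypothesis says that $\{1\}$ has positive measure, so $G$ is finite and the trivial subgroup is open.

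For $k\ge1$, let $\nu$ be the image of Haar measure on $G^k$ under $(x_1,\ldots,x_k)\mapsto[x_1,\ldots,x_k]$, which is a Radon measure on $G$. The Haar measure of $C_G(g)$ is $1/[G:C_G(g)]$, and is an upper semicontinuous function of $g$ because the set of commuting pairs is closed. By Fubini's theorem its integral against $\nu$ is positive. Thus $\nu(X_n)>0$ for some $n$, and by inner regularity there is a compact set $X\subset X_n$ with $\nu(X)>0$.

By Lemma \ref{lem:locally.constant}, the elements of $X$ have only finitely many centralisers between them, so there is an open normal subgroup $K$ that centralises $X$. The closed normal subgroup $Z=C_G(K)$ then satisfies $\nu(Z)>0$, which is to say that the solutions to $[x_1,\ldots,x_k]=1$ have positive Haar measure in $(G/Z)^k$. By induction there is an open subgroup $H$ of $G$ with $\gamma_k(H)\le Z$. The subgroup $H\cap K$ is open and satisfies $\gamma_{k+1}(H\cap K)\le[Z,K]=1$, as required.
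\end{proof}

\end{document}
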